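# Crystalline cohomology of curves and abelian varieties in time polynomial in log p

Claude

*Autonomous unpublished manuscript*

**Abstract.** For curves of fixed genus and principally polarized abelian varieties of fixed dimension, we compute the matrix of Frobenius on first crystalline cohomology in expected time polynomial in log p and almost linear in the precision. Previous algorithms for this matrix take time at least p^{1/2}. The result is unconditional and covers all primes and all Newton polygons. It gives polynomial-time algorithms for p-adic heights on elliptic curves and for Ekedahl–Oort types. It also gives the zeta function of any curve of genus g over a field with pⁿ elements in time n^{2+ε}(log p)^{O(g)}.

## 1. Introduction

Let $k=\mathbb F_q$ with $q=p^n$. Let $W$ be its ring of Witt vectors, with Frobenius $\sigma$, and put $W_M=W/p^M$. We present $W$ as $\mathbb Z_p[T]/(f)$, where $f$ is monic of degree $n$ with coefficients in $[0,p)$.

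The first de Rham cohomology of a curve or abelian scheme over $W_M$ is the crystalline cohomology of its special fibre, so it carries a Frobenius operator. The matrix of this operator is what Kedlaya's algorithm computes. It contains more information than the zeta function: it describes the $p$-power torsion group schemes and the Cartier operator, and it is needed for $p$-adic heights. For fixed genus it has $O(nM\log p)$ bits. We show that it can be computed in polynomial time.

### 1.1 Previous results

The genus is fixed in all the bounds below.

**Frobenius matrices.** The algorithms of Kedlaya [Ke] and Tuitman [Tu] take time quasi-linear in $p$. Booher [Bo] recently computed the integral crystalline cohomology of a curve with a suitable lift, in time polynomial in $p$. The best dependence on $p$ is $p^{1/2+o(1)}$, due to Harvey [H1] for hyperelliptic curves and extended to cyclic covers in [ABCMT]. Average polynomial time algorithms [H3] do not improve the cost for a single prime.

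**Derived invariants.** The bound $p^{1/2+o(1)}$ is also the one given for Cartier–Manin matrices [BGS, Su] and for $p$-adic heights on elliptic curves. Harvey [H2] computes the height modulo $p^M$ in time $\tilde O(pM^2)$, or $\tilde O(p^{1/2}M^{5/2})$ if $p>6M$.

**Zeta functions.** The Schoof–Pila method [Pi] is polynomial in $\log q$, but yields only the characteristic polynomial. The bound $(\log q)^{O(g)}$ is proved in [AGS] for hyperelliptic curves in large characteristic. For fixed $p$, the general $p$-adic algorithms take time $\tilde O(n^3)$. Almost quadratic time is known for special classes, such as the ordinary hyperelliptic curves treated in [LL, CL].

**Higher-dimensional isogenies.** The closest work is Robert's [R2]. He computes the canonical lift of an ordinary elliptic curve in time polynomial in $\log p$, and counts its points in time $\tilde O(n^2\log^{O(1)}p)$. He outlines an extension to ordinary abelian varieties. That method uses a lift to which Frobenius itself lifts. Frobenius does not lift to a general deformation, even in the ordinary case.

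I know of no earlier algorithm, even in genus one, that computes the Frobenius matrix of a given lift in time polynomial in $\log p$.

### 1.2 New results

A *family* consists of:

- an affine scheme $S$ of finite type over $\mathbb Z$;
- a principally polarized abelian scheme $\mathcal A/S$ of dimension $g\ge1$, or a smooth projective curve $\mathcal A/S$ of genus $g\ge 1$;
- a basis $\omega$ of $H^1_{dR}(\mathcal A/S)$.

For each $g$, finitely many families contain all curves of genus $g$ over all the rings $W_M$. One takes Weierstrass equations, or affine charts of the tricanonical Hilbert scheme. The same holds for principally polarized abelian varieties (§2.2).

Let $s\in S(W_M)$, and let $A$ be the special fibre of $\mathcal A_s$, or its Jacobian. The Frobenius $\mathrm{Fr}:A\to A^{(p)}$ and the Verschiebung $\mathrm{Ver}:A^{(p)}\to A$ act on crystalline cohomology. They induce linear maps
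$$F:H^1_{dR}(\mathcal A_{\sigma s})\to H^1_{dR}(\mathcal A_s),\qquad V:H^1_{dR}(\mathcal A_s)\to H^1_{dR}(\mathcal A_{\sigma s}).$$

**Theorem 1.** There is an absolute constant $c$ with the following property. For every family and every $\varepsilon>0$, there is a Las Vegas algorithm that takes $p,f,M$ and $s\in S(W_M)$, and returns the matrices of $F$ and $V$ in the bases $\omega(s)$ and $\omega(\sigma s)$. Its expected number of bit operations is
$$O\big(n^{2+\varepsilon}(\log p)^{cg}+(nM)^{1+\varepsilon}(\log p)^{2+\varepsilon}\big).$$
The implied constant depends only on the family and on $\varepsilon$.

In the corollaries, times are expected times of Las Vegas algorithms, and $O(g)$ in an exponent has an absolute constant.

**Corollary 2.** For any curve of fixed genus $g$, or principally polarized abelian variety of fixed dimension $g$, over $\mathbb F_{p^n}$, the following can be computed in time $O\big(n^{2+\varepsilon}(\log p)^{O(g)}\big)$:

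1. the zeta function;
2. the Dieudonné module of $A[p]$, and hence the Cartier–Manin matrix, the $a$-number and the Ekedahl–Oort type.

**Corollary 3.** Fix an elliptic curve $E/\mathbb Q$ and $P\in E(\mathbb Q)$. For a good ordinary prime $p\geq5$, the cyclotomic $p$-adic height of $P$ can be computed modulo $p^M$ in time $O\big((\log p)^{O(1)}+(M\log p)^{2+\varepsilon}\big)$.

**Corollary 4.** Fix rationals $0<\beta<\alpha<1$ and an integer $d\ge3$. The residues of $\binom{\lfloor\alpha p\rfloor}{\lfloor\beta p\rfloor}$ and $(\lfloor p/d\rfloor!)^d$ modulo $p$ can be computed in time polynomial in $\log p$. So can that of $\lfloor p/d\rfloor!$ when $\gcd(d,p-1)=1$.

When $p\equiv1$ modulo the denominators, these binomial coefficients are classically given by Jacobi sums. Corollary 4 covers every congruence class, where the general method [BGS] takes time $p^{1/2+o(1)}$.

These are asymptotic results. The algorithm contains a very large finite amount of data depending on the family. I claim neither practicality nor polynomial dependence on $g$.

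### 1.3 Method and credit

We start from the key idea of Kunzweiler and Robert [KR], which goes back to [R2]. To deform an isogeny of large degree, embed it by Kani's lemma in a higher-dimensional isogeny of smooth degree, and deform the small factors one at a time.

We embed $\mathrm{Fr}$ in an endomorphism $\Phi$ of $Z=A^4\times(A^{(p)})^4$ of degree prime to $p$. Its kernel deforms to any lift $\tilde Z$, giving an isogeny $\tilde Z\to\tilde Z'$ to another lift of $Z$. In [KR, R2] the lift is adjusted until the two ends agree. We instead let them differ, and identify their cohomology by the Gauss–Manin connection. This writes crystalline Frobenius as a block of a product of $O(\log p)$ matrices and one parallel transport.

Proposition 11 is Robert's interpolation technique [R1]. Lemma 10 rests on Mumford's theta groups. The use of the Gauss–Manin connection in point counting is due to Lauder [La]. Section 5 adapts the bit-burst method of Chudnovsky and Chudnovsky, whose $p$-adic form is in [CMTV]. Here it must be made uniform in $p$ and $n$.

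## 2. Preliminaries

"Fixed" and "bounded" mean depending only on the family. Arithmetic in $W_M$ costs $\tilde O(nM\log p)$ bit operations. We use three further algorithmic results.

- A polynomial of degree $b$ over a finite field $k'$ can be factored in an expected $b^{O(1)}\log|k'|$ field operations (Cantor–Zassenhaus). An extension of degree $b$ can be constructed within the same bound.
- A positive integer can be written as a sum of four squares in expected polynomial time, unconditionally [RS].
- Any power $\sigma^j$ with $0\le j<n$ can be applied to an element of $W_M$ in time $O((nM)^{1+\varepsilon}(\log p)^{2+\varepsilon})$. This is shown in [Hu], using Kedlaya–Umans modular composition.

### 2.1 Fixed morphisms

**Lemma 5.** Let $Y\to Y'$ be a fixed morphism of schemes of finite type over $\mathbb Z$.

(a) It can be evaluated at a point over $W_M$ or over a finite field in $O(1)$ ring operations. The same holds for a fixed map of vector bundles.

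(b) If the fibre over a given $k$-point is finite, its $k$-points can be listed using $O(1)$ field operations and factorizations of bounded degree.

(c) Suppose the morphism is smooth. Given $y'\in Y'(W_M)$ and a $k$-point of $Y$ above its reduction, that point can be lifted to a $W_M$-point above $y'$ in time $\tilde O(nM\log p)$.

*Proof.* Fix finite affine covers, with equations and transition maps, as part of the algorithm. A point over a local ring lies in every chart that contains its reduction. This gives (a).

In (b) we solve a zero-dimensional system of bounded size by Gröbner bases and root finding.

For (c), choose standard smooth charts. Lift the free coordinates arbitrarily and find the others by Newton iteration. ∎

### 2.2 Models

All abelian schemes below are principally polarized. Let $(X,\lambda)$ have dimension $d$, and let $\mathcal P$ be the Poincaré bundle. Put $L_X=((1,\lambda)^*\mathcal P)^{3}$ and $m=6^d-1$. The bundle $L_X$ is symmetric and very ample.

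A *model* of $X$ is an embedding in $\mathbb P^m$ by the complete linear system of $L_X$, that is, a linear rigidification. Models exist Zariski-locally on the base. We use the following facts.

- Principally polarized abelian schemes with a model are represented by a quasi-projective $\mathbb Z$-scheme $H_d$. It is locally closed in $\mathrm{Hilb}\times\mathbb P^m$, where a point records the image of $X$ and its origin [GIT, Prop. 7.3]. We write $X_x$ for the abelian scheme at a point $x$.
- $H_d$ is smooth over $\mathbb Z$, because principally polarized abelian schemes are unobstructed [Oo, Thm. 2.4.1].
- Over an algebraically closed field, $L_X$ is the sixth power of an ample bundle. Hence models are projectively normal [M2, Thm. 9].

Over a finite open cover of $H_d\times H_d$, fix models of $X_x^4\times X_y^4$. By Lemma 5 we can compute these product models and evaluate their inclusions and projections. We can likewise evaluate the group law. Only the dimensions $d=g,8g,64g$ will occur.

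### 2.3 Isogenies

Write $\varphi^\dagger$ for the adjoint of $\varphi:X\to Y$ with respect to the polarizations. Call $\varphi$ an *$N$-isogeny* if $\dim X=\dim Y$ and $\varphi^\dagger\varphi=N$. Over a field, this implies $\varphi^*L_Y\cong L_X^N$, by the definition of $L_X$. Frobenius is a $p$-isogeny, and $\mathrm{Fr}^\dagger=\mathrm{Ver}$.

Suppose $N$ is invertible on the base. The kernels of $N$-isogenies from $X$ are then exactly the *Lagrangian* subgroups of $X[N]$, meaning the isotropic subgroups of order $N^d$ [M1, §23].

Call an $N$-isogeny over $k$ *free* if $p\nmid N$ and its geometric kernel is isomorphic to $(\mathbb Z/N)^d$.

**Lemma 6.** (a) A free $ab$-isogeny $\varphi$ from $X$ factors over $k$ as $\varphi'\psi$. Here $\psi$ is an $a$-isogeny with kernel $K=\ker\varphi\cap X[a]$, and $\varphi'$ is a free $b$-isogeny.

(b) (Kani [Kan], Robert [R1].) Let $\varphi:X\to Y$ be an $a$-isogeny, and let $N>a$ be prime to $ap$. Let $\alpha\in M_4(\mathbb Z)$ satisfy $\alpha^t\alpha=N-a$. Then
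$$\Phi(u,v)=(\alpha u-\varphi^\dagger v,\ \varphi u+\alpha^t v)$$
is a free $N$-isogeny from $X^4\times Y^4$ to itself.

*Proof.* (a) We have $K=b\ker\varphi$, of order $a^d$. For $P\in\ker\varphi$ and $Q\in K$, the Weil pairings satisfy $e_a(bP,Q)=e_{ab}(P,Q)=1$. So $K$ is Lagrangian. From $\psi^\dagger\varphi'^\dagger\varphi'\psi=ab=\psi^\dagger b\psi$ we get $\varphi'^\dagger\varphi'=b$. Finally, $\ker\varphi'\cong\ker\varphi/K\cong(\mathbb Z/b)^d$.

(b) Integer matrices commute with the diagonal actions of $\varphi$ and $\varphi^\dagger$. Multiplying out gives $\Phi^\dagger\Phi=N$, so $\ker\Phi$ has order $N^{8d}$. It contains $\Phi^\dagger(u,0)=(\alpha^tu,-\varphi u)$ for every $u\in X^4[N]$. This map is injective because $\gcd(a,N)=1$. Hence $\ker\Phi\cong X^4[N]\cong(\mathbb Z/N)^{8d}$. ∎

A suitable $\alpha$ is the matrix of multiplication by an integral quaternion of norm $N-a$. It is found by writing $N-a$ as a sum of four squares.

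For $a\in\{1,2,3\}$, let $\Lambda_{d,a}\to H_d[1/a]$ be the finite étale scheme of Lagrangian subgroups of the $a$-torsion. Let $\mathcal T_{d,a}\to\Lambda_{d,a}$ be the scheme of models of the universal quotient. It is a Zariski-locally trivial $\mathrm{PGL}_{m+1}$-torsor. Its points are the triples $(x,y,\varphi)$ in which $\varphi:X_x\to X_y$ is an $a$-isogeny.

This fixed scheme has three properties that we use.

- The source map $(x,y,\varphi)\mapsto x$ is smooth.
- Pullback by $\varphi$ on $H^1_{dR}$ is a fixed map of vector bundles on $\mathcal T_{d,a}$.
- The map $\mathcal T_{d,1}\to H_d\times H_d$ has finite fibres. Moreover, a $1$-isogeny is determined by its action on the $\ell$-torsion, for any prime $\ell\geq3$ other than $p$ [M1, §21, Thm. 5].

### 2.4 Crystalline cohomology

Let $\mathcal H$ be the bundle $H^1_{dR}$ on $H_d$, with its Gauss–Manin connection $\nabla$. For $z\in H_d(W_M)$ with reduction $\bar z$, there is a canonical isomorphism
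$$c_z:z^*\mathcal H\to H^1_{crys}(X_{\bar z}/W_M).$$
It is functorial for morphisms of abelian schemes over $W_M$. If $z\equiv z'\pmod p$, put
$$\tau_{z,z'}=c_z^{-1}c_{z'}:z'^*\mathcal H\to z^*\mathcal H .$$

Suppose $z,z'$ lie in an affine open $U$ with étale coordinates $t=(t_1,\dots,t_h):U\to\mathbb A^h_{\mathbb Z}$. Put $\nabla_i=\nabla(\partial/\partial t_i)$ and $\delta=t(z')-t(z)$. Then, for $v\in\mathcal H(U)$,
$$\tau_{z,z'}(z'^*v)=\sum_{\nu\in\mathbb N^h}\frac{\delta^\nu}{\nu!}\,z^*(\nabla^\nu v).\tag{1}$$
Here $\delta^\nu/\nu!$ is formed with the divided powers on $(p)$. The same statements hold over $W$, and for every $p$, including $2$.

These facts say that relative crystalline cohomology is a crystal whose connection is $\nabla$; see [BO, §§4, 6, 7] and [BBM, §2.5]. We also use that the $p$-curvature of $\nabla$ modulo $p$ is nilpotent [Kat, Thm. 5.10].

## 3. Torsion points and quotients over k

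Call a quantity *small* if it is $O((\log p)^{Cg})$ for an absolute constant $C$. Call a computation *cheap* if its expected cost is $\tilde O(n^2)$ times a small quantity.

Over an extension of $k$ of small degree, linear algebra of small size is cheap. So is factoring a polynomial of small degree. A small number of cheap computations is cheap. We nest this last remark only an absolute number of times, so the exponent stays linear in $g$.

In this section $X\subset\mathbb P^m$ is a model over $k$ of dimension $d\le64g$, and $\ell\ne p$ is a prime with $\ell=O(\log p)$.

### 3.1 The coordinate ring

Let $\Gamma=\bigoplus\Gamma_j$ be the homogeneous coordinate ring of $X$. For $j\geq1$ we have $\Gamma_j=H^0(X,L_X^j)$, of dimension $(6j)^d$. This is small for $j=O(\ell^2)$.

**Lemma 7.** Arithmetic in $\Gamma$ in degrees $O(\ell^2)$ is cheap.

*Proof.* By Gotzmann's theorem there is a bounded $D$ such that the ideal $I$ of $X$ is generated in degrees at most $D$, and the Hilbert point of $X$ is the subspace $I_D$. Bounded linear algebra then gives $\Gamma_j$ for $j\le D$.

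For $j\geq D$, the ideal has no minimal generator of degree $j+1$. Therefore the Koszul sequence
$$\textstyle\bigwedge^2\Gamma_1\otimes\Gamma_{j-1}\to\Gamma_1\otimes\Gamma_j\to\Gamma_{j+1}\to0$$
is exact. Taking cokernels inductively gives a monomial basis of each $\Gamma_j$, together with the matrices of multiplication by the variables. These matrices suffice to multiply arbitrary elements. ∎

A tuple of forms of equal degree *represents* a morphism $\psi:X\to\mathbb P^{m'}$ if it is not identically zero on $X$ and gives $\psi$ wherever it is nonzero.

**Lemma 8.** Work over an extension $k'$ of $k$. Suppose that $(G_a)$ represents $\psi$ and that $\psi^*\mathcal O(1)\cong L_X^j$. Consider the linear equations
$$F_aG_b=F_bG_a\quad\text{for all }a,b,\qquad F_a\in\Gamma_j\otimes k'.$$
Their solutions form a line. This line is spanned by a tuple that represents $\psi$ and has no common zero on $X$.

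*Proof.* The pullbacks of the coordinates give such a tuple $F^0$. Any solution is $uF^0$ for a rational function $u$. Since $F^0$ has no common zero, $u$ is regular, hence constant. ∎

There is a fixed finite list of *addition laws*. These are tuples of bihomogeneous forms $B(P,Q)$, with coefficients regular on a chart of $H_d$. Each value $B(P,Q)$ is either zero or a coordinate vector of $P+Q$, and at every pair $(P,Q)$ some law is nonzero.

To construct them, write the universal addition map by fractions on finitely many basic opens $D(u)$. Then clear denominators with one extra factor of $u$. Negation has a similar list.

### 3.2 Torsion and quotients

**Lemma 9.** One can cheaply construct an extension of $k$ of small degree over which $X[\ell]$ is rational, and list the points of $X[\ell]$.

*Proof.* We have $[i]^*L_X\cong L_X^{i^2}$. Suppose $[i]$ is represented by forms of degree $i^2$ without common zero. Substitute these forms and the coordinates into the addition laws. Some law gives a tuple representing $[i+1]$. Lemma 8 converts it to a tuple of degree $(i+1)^2$ without common zero.

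We thus obtain such a tuple for $[\ell]$. Compose it with $m$ linear forms cutting out the origin. This gives $G_1,\dots,G_m\in\Gamma_{\ell^2}$ whose zero scheme is the étale scheme $X[\ell]$.

For $j>m\ell^2$, twist the Koszul complex of the $G_a$ by $L_X^j$. Its terms are sums of ample line bundles on an abelian variety, so they have no higher cohomology. Neither do its homology sheaves, which have finite support. Hence taking global sections commutes with taking homology, and
$$Q_j:=\Gamma_j/(G_1,\dots,G_m)_j\cong H^0(X[\ell],L_X^j).$$

Take $j=m\ell^2+1$, and pass to the least extension of $k$ with at least $2\ell^{4d}$ elements. Choose random linear forms $u,v$. With probability at least $1/2$, the form $u$ vanishes nowhere on $X[\ell]$ and $v/u$ separates its points. Equivalently, $u:Q_j\to Q_{j+1}$ is invertible and $u^{-1}v$ has distinct eigenvalues. We test this condition and repeat until it holds.

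Frobenius acts on $X[\ell]$ through an element of $\mathrm{GL}_{2d}(\mathbb F_\ell)$, whose order is less than $\ell^{2d}$. So $u^{-1}v$ diagonalizes over an extension of small degree. Its eigenlines correspond to the points of $X[\ell]$. If $x_0,\dots,x_m$ are the coordinates, the eigenvalues of the operators $u^{-1}x_a$ on an eigenline are the coordinates of that point. ∎

**Lemma 10.** Let $\ell$ be odd. Let $K\subset X[\ell]$ be a Lagrangian subgroup defined over $k$, listed over an extension $k'$ of small degree. One can cheaply compute a model of $Y=X/K$ over $k$. One can also compute forms of degree $\ell$ over $k$, without common zero on $X$, that give the $\ell$-isogeny $\psi:X\to Y$.

*Proof.* An isomorphism $\psi^*L_Y\cong L_X^\ell$ identifies $H^0(Y,L_Y)$ with a subspace $\Sigma\subset\Gamma_\ell$.

The total space of $\psi^*L_Y$ is $X\times_YL_Y$. An element $b\in K$ acts on it by $(x,v)\mapsto(x+b,v)$. This gives a representation $\rho$ of $K$ on $\Gamma_\ell\otimes k'$ whose invariants are $\Sigma\otimes k'$.

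Since $L_Y$ is symmetric, $[-1]$ lifts to an automorphism $\iota_Y$ of its total space. The map $(x,v)\mapsto(-x,\iota_Yv)$ gives an operator $\iota$ on $\Gamma_\ell\otimes k'$ with $\iota\rho_b\iota^{-1}=\rho_{-b}$. Therefore
$$\rho_b\,\iota\,\rho_b^{-1}\iota^{-1}=\rho_{2b}.\tag{2}$$

Let $\jmath$ be the embedding of $X$ given by a basis of $\Gamma_\ell$. The addition and negation laws give tuples representing $P\mapsto\jmath(P+b)$ and $P\mapsto\jmath(-P)$. By Lemma 8, these determine $\rho_b$ and $\iota$ up to scalars.

The scalars cancel in (2). Since $2K=K$, we obtain the whole representation $\rho$, and hence $\Sigma\otimes k'$. The reduced echelon basis of this subspace is defined over $k$ and gives the required forms.

The Hilbert point of $Y$ is the kernel of $\mathrm{Sym}^D\Sigma\to\Gamma_{\ell D}$, and its origin is $\psi(0)$. ∎

## 4. Frobenius as a chain of bounded isogenies

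List the primes that are at least $5$ and different from $p$ in increasing order. Let $\mathcal L$ be the shortest initial segment whose product exceeds $3p$, and let $\ell_0$ be the next prime in the list. By Chebyshev's estimate, all these primes are $O(\log p)$.

Let $\varphi:X\to Y$ be an isogeny between models. Its *table at $\ell$* is the list of pairs $(P,\varphi P)$ for $P\in X[\ell]$, over an extension of $k$ of small degree. By *tables* we mean tables at all $\ell\in\mathcal L\cup\{\ell_0\}$. Each table has its own field, and we never form their compositum.

Two operations on tables are cheap.

- **(T1)** For an $a$-isogeny $\varphi$ and $\ell\nmid a$, the table of $\varphi$ gives that of $\varphi^\dagger$, because $\varphi^\dagger(\varphi P)=aP$. It therefore gives the table of the map $\Phi$ in Lemma 6(b).
- **(T2)** Suppose $\varphi=\varphi'\psi$, where $\psi$ can be evaluated cheaply and has degree prime to $\ell$. Then the pairs $(\psi P,\varphi P)$ form the table of $\varphi'$ at $\ell$.

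A $1$-isogeny between two models can be found cheaply from its table at $\ell_0$. List the relevant fibre of $\mathcal T_{d,1}\to H_d\times H_d$ by Lemma 5(b), and select the unique element that matches the table.

**Proposition 11.** Let $\varphi:X\to Y$ be an $a$-isogeny between models of dimension $8g$ over $k$, where $a\le3p$ is a power of $2$ or $3$. Given its tables, one can cheaply evaluate $\varphi$ at any point over an extension of small degree.

*Proof.* Apply Lemma 6(b) with $N=\prod_{\ell\in\mathcal L}\ell$. By (T1) we have tables of the resulting free $N$-isogeny $\Phi$.

Treat the primes $\ell\in\mathcal L$ in turn. The table at $\ell$ of the remaining isogeny lists the $\ell$-torsion in its kernel. This subgroup is Lagrangian and defined over $k$, by Lemma 6(a). Factor off the quotient by Lemma 10. Then update the tables at the unused primes by (T2).

At the end a $1$-isogeny remains, and we find it from its table at $\ell_0$. We have now written $\Phi$ as a composite of $O(\log p)$ maps over $k$, each of which can be evaluated cheaply. The point $\varphi(P)$ is the fifth component of $\Phi(P,0,\dots,0)$. ∎

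Put $r=2$ if $p$ is odd, and $r=3$ if $p=2$. Let $r^e$ be the least power of $r$ exceeding $p$. Then $r^e\le3p$.

Let $A$ be a model of dimension $g$ over $k$. Let $\bar z_0\in H_{8g}(k)$ be the product model of $Z=A^4\times(A^{(p)})^4$. From now on, $\Phi:Z\to Z$ denotes the free $r^e$-isogeny attached to $\mathrm{Fr}$ by Lemma 6(b).

**Proposition 12.** One can cheaply compute triples $(\bar z_{i-1},\bar z_i,\varphi_i)$ for $1\le i\le e+1$ such that
$$\bar z_{e+1}=\bar z_0,\qquad\Phi=\varphi_{e+1}\circ\cdots\circ\varphi_1.$$
The first $e$ triples lie in $\mathcal T_{8g,r}(k)$, and the last lies in $\mathcal T_{8g,1}(k)$.

*Proof.* Frobenius raises coordinates to the $p$-th power. So Lemma 9 and (T1) give tables of $\Psi_0=\Phi$.

Let $1\le i\le e$. Suppose we have tables of a free $r^{e-i+1}$-isogeny $\Psi_{i-1}:X_{\bar z_{i-1}}\to Z$. List the $r$-torsion of its source by Lemma 9, and evaluate $\Psi_{i-1}$ on it by Proposition 11. This gives
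$$K=\ker\Psi_{i-1}\cap X_{\bar z_{i-1}}[r].$$
By Lemma 6(a), $K$ is Lagrangian and defined over $k$.

List the $k$-points of $\Lambda_{8g,r}$ above $\bar z_{i-1}$. Lift each to $\mathcal T_{8g,r}$ by a fixed local section, and keep the triple whose isogeny $\varphi_i$ kills $K$. Then $\Psi_{i-1}=\Psi_i\varphi_i$, where $\Psi_i$ is a free $r^{e-i}$-isogeny. Its tables follow from (T2).

Finally, $\varphi_{e+1}=\Psi_e$ is a $1$-isogeny, which we find from its table at $\ell_0$. ∎

The primes in $\mathcal L$ play no further role. Only the fixed schemes $\mathcal T_{8g,r}$ and $\mathcal T_{8g,1}$ are needed to lift the chain.

## 5. Parallel transport in quasi-linear time

**Proposition 13.** Fix $d$. Given $z,z'\in H_d(W_M)$ with $z\equiv z'\pmod p$, the matrix of $\tau_{z,z'}$ can be computed in time $\tilde O(nM\log p)$.

We compute exactly in the ring $\mathcal O=\mathbb Z[T]/(f)\subset W$. In the monomial basis, one reduction modulo $f$ can add about $n\log p$ bits to each coefficient. We avoid this with the Horner basis, familiar from rings attached to binary forms.

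For $1\le i\le n$, write $f=T^if_i+r_i$ with $\deg r_i<i$. The $f_i$ form a $\mathbb Z$-basis of $\mathcal O$. Define
$$\Big\|\sum c_if_i\Big\|=np\sum|c_i|.$$

**Lemma 14.** We have $\|uv\|\le\|u\|\,\|v\|$. Elements of norm at most $2^b$ can be multiplied in time $\tilde O(n(b+\log p))$. Modulo any integer, conversion between the Horner and monomial bases takes $\tilde O(n)$ ring operations.

*Proof.* For $u\in\mathbb Z[T]$, expand $u/f$ as a polynomial plus $\sum_{i\ge1}c_iT^{-i}$. Then $u\bmod f=f\sum_{i\geq1}c_iT^{-i}$. Taking polynomial parts gives
$$u\bmod f=\sum_{i=1}^nc_if_i.$$
So each conversion is one truncated power series multiplication or division.

Next,
$$\frac{f_if_j}{f}=\frac{f-r_i-r_j}{T^{i+j}}+\frac{r_ir_j}{fT^{i+j}}.$$
The last term has degree at most $-n-2$, so it does not affect $c_1,\dots,c_n$. The coefficients of $f-r_i-r_j$ have absolute value less than $p$. Hence the coordinates of $f_if_j$ have absolute sum at most $np$, which proves the inequality.

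To multiply, work in the monomial basis modulo $2^{2b+2}$, convert back, and take least absolute residues. ∎

*Proof of Proposition 13.* Cover $H_d$ by finitely many fixed affine opens that have étale coordinates and on which $\mathcal H$ is free. Let $U$ be one containing the common reduction $\bar z$. A point of $U(W)$ above $\bar z$ is determined by its coordinates $t$. It can be computed from them to any precision by Lemma 5(c).

**Step 1: a differential equation with polynomial coefficients.** The module $\mathcal H(U)$ is flat over $\mathbb Z[t]$. It therefore embeds in $\mathcal H(U)\otimes_{\mathbb Z[t]}\mathbb Q(t)$, which is finite-dimensional over $\mathbb Q(t)$.

Fix a row $\mathbf v$ of elements of $\mathcal H(U)$ that spans this space and includes our basis of $\mathcal H|_U$. Clearing denominators gives a fixed nonzero $\Delta\in\mathbb Z[t]$ and fixed matrices $N_i$ over $\mathbb Z[t]$ with
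$$\Delta\,\nabla_i\mathbf v=\mathbf vN_i.$$

Let $u,u'\in U(W)$ lie above $\bar z$, and put $\delta=t(u')-t(u)$. For $v\in\mathcal H(U)$ define
$$y_v(\xi)=\sum_\nu\xi^{|\nu|}\frac{\delta^\nu}{\nu!}\,u^*(\nabla^\nu v).$$
Differentiation gives $y_v'=\sum_i\delta_iy_{\nabla_iv}$. The Leibniz rule gives $y_{Pv}=P(t(u)+\xi\delta)\,y_v$ for $P\in\mathbb Z[t]$.

Let $Y=\sum_jY_j\xi^j$ be the matrix whose columns are the $y_v$ for $v$ in $\mathbf v$. Then
$$\Delta(t(u)+\xi\delta)\,Y'=Y\sum_i\delta_iN_i(t(u)+\xi\delta).\tag{3}$$
The $Y_j$ have entries in $W$, and $Y_0=u^*\mathbf v$. By (1), the matrix of $\tau_{u,u'}$ is a submatrix of $Y(1)$.

**Step 2: truncation.** Suppose $\delta\equiv0\pmod{p^a}$, with $1\le a\le M$. If $(p,a)\neq(2,1)$, then
$$v_p(\delta^\nu/\nu!)\ge|\nu|\Big(a-\frac1{p-1}\Big)\ge\frac{a|\nu|}2 .$$

If $p=2$, the derivation $(\partial/\partial t_i)^2$ vanishes modulo $2$. So $\nabla_i^2$ modulo $2$ is a $p$-curvature operator, and it is nilpotent. Thus $\nabla_i^C\mathcal H(U)\subset2\mathcal H(U)$ for a fixed $C$. It follows that $\nabla^\nu v$ is divisible by $2^{\lfloor|\nu|/(hC)\rfloor}$.

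In every case there is an explicit $J=O(M/a)$ such that $Y_j\equiv0\pmod{p^M}$ for all $j\ge J$.

**Step 3: one short step.** Suppose in addition that the coordinates of $u$ and $u'$ lie in $\mathcal O$ and have norm $(np^a)^{O(1)}$. Suppose also that $v_p(\Delta(t(u)))=O(a)$. We claim that $\tau_{u,u'}$ modulo $p^M$ can be computed in time $\tilde O(nM\log p)$.

Write (3) as $(\sum_l\Delta_l\xi^l)Y'=Y\sum_lC_l\xi^l$. Both sums have degree at most a fixed $L$. Comparing coefficients, with $Y_j=0$ for $j<0$, gives
$$(j+1)\Delta_0Y_{j+1}=\sum_{l=0}^LY_{j-l}\big(C_l-(j-l)\Delta_{l+1}\big).$$

Put $R_j=(Y_j,\dots,Y_{j-L},\sum_{i<j}Y_i)$. The recurrence takes the form $(j+1)\Delta_0R_{j+1}=R_jE_j$. Here $E_j$ is a matrix of bounded size over $\mathcal O$. For $j<J$, its entries have norm $(nMp^a)^{O(1)}$. Hence
$$J!\,\Delta_0^J\,R_J=R_0E_0E_1\cdots E_{J-1}.\tag{4}$$

Compute $E_0\cdots E_{J-1}$ and $J!\Delta_0^J$ exactly by balanced product trees. By Lemma 14, a product of $j$ factors has entries of norm $(nMp^a)^{O(j)}$. So each level of the trees costs
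$$\tilde O\big(nJ(a\log p+\log(nM))\big)=\tilde O(nM\log p),$$
and there are $O(\log(2M))$ levels.

The valuation of $J!\Delta_0^J$ is $O(Ja)=O(M)$. It therefore suffices to compute $R_0$ to precision $O(M)$ and divide in (4). This gives $R_J$, and hence $Y(1)$, modulo $p^M$. The claim follows.

**Step 4: choosing a path.** Lift $t(z)$ to $W^h$. For $a\ge1$, let $b\in\mathcal O^h$ be its representative modulo $p^a$ whose Horner coordinates lie in $[0,p^a)$. We perturb $b$ to keep it away from the zeros of $\Delta$.

Fix a nonzero term $\gamma t^\mu$ of $\Delta$ of maximal total degree. The $\mu$-th finite difference of $w\mapsto\Delta(b+p^aw)$ equals $\gamma\,\mu!\,p^{a|\mu|}$. It is an integer combination of the values at the integer vectors $0\le w\le\mu$. So one of these boundedly many vectors satisfies
$$v_p\big(\Delta(b+p^aw)\big)\le a|\mu|+\log_2|\gamma\,\mu!|=O(a).$$
Choose the first such $w$ in a fixed order.

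Do this for $a=2^i$, for $0\le i\le I=\lceil\log_2M\rceil$. Let $u_i$ be the point above $\bar z$ with coordinates $b+p^aw$. For $i<I$, the pair $(u_i,u_{i+1})$ satisfies the hypotheses of Step 3 with $a=2^i$. Also $u_I\equiv z\pmod{p^M}$. Thus
$$\tau_{u_0,z}\equiv\tau_{u_0,u_1}\cdots\tau_{u_{I-1},u_I}\pmod{p^M}$$
is computed in time $\tilde O(nM\log p)$.

The point $u_0$ depends only on $\bar z$. Repeating the construction for $z'$ therefore gives $\tau_{z,z'}=\tau_{u_0,z}^{-1}\tau_{u_0,z'}$. ∎

## 6. Proof of Theorem 1

If the family consists of curves, replace it by its relative Jacobian. The first de Rham cohomologies are canonically isomorphic, compatibly with the crystalline structure.

Fix models over a finite open cover of $S$. Then $s$ gives a point $x\in H_g(W_M)$, and $\sigma s$ gives $\sigma x$. The changes of basis between $\omega$ and the local bases of $\mathcal H$ are fixed maps of vector bundles. Computing $\sigma s$ costs $O((nM)^{1+\varepsilon}(\log p)^{2+\varepsilon})$.

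Let $z_0\in H_{8g}(W_M)$ be the product model of $X_x^4\times X_{\sigma x}^4$. It reduces to the model $\bar z_0$ of $Z$.

**Find the chain.** Apply Proposition 12. This is cheap, so it costs $O(n^{2+\varepsilon}(\log p)^{cg})$ for an absolute constant $c$.

**Deform the chain.** The source maps of $\mathcal T_{8g,r}$ and $\mathcal T_{8g,1}$ are smooth. By Lemma 5(c), we can successively lift the triples to $W_M$-points $(z_{i-1},z_i,\tilde\varphi_i)$, starting at $z_0$. We obtain an isogeny
$$\tilde\Phi=\tilde\varphi_{e+1}\cdots\tilde\varphi_1:X_{z_0}\to X_{z_{e+1}}$$
that reduces to $\Phi$, with $z_{e+1}\equiv z_0\pmod p$.

Lemma 5(a) gives the matrix of each $\tilde\varphi_i^*$ on de Rham cohomology. Their product is the matrix of $\tilde\Phi^*$. Since $e=O(\log p)$, this stage costs $\tilde O(nM\log^2p)$.

**Compare the two ends.** Compute $\tau_{z_{e+1},z_0}$ by Proposition 13. Functoriality of the comparison isomorphism gives $c_{z_0}\tilde\Phi^*=\Phi^*_{crys}\,c_{z_{e+1}}$. Therefore
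$$c_{z_0}^{-1}\,\Phi^*_{crys}\,c_{z_0}=\tilde\varphi_1^*\cdots\tilde\varphi_{e+1}^*\;\tau_{z_{e+1},z_0}.\tag{5}$$
We have computed the right side, so we know the crystalline action of $\Phi$ on $z_0^*\mathcal H$.

**Read off $F$ and $V$.** By the definition of $\Phi$,
$$\mathrm{Fr}=\mathrm{pr}_5\circ\Phi\circ\mathrm{in}_1,\qquad\mathrm{Ver}=-\mathrm{pr}_1\circ\Phi\circ\mathrm{in}_5 .$$
These inclusions and projections lift to $X_{z_0}=X_x^4\times X_{\sigma x}^4$. Their actions on de Rham cohomology are given by Lemma 5(a). Composing them with (5) gives $F$ and $V$.

Adding the costs proves the bound. Randomness is used only in Las Vegas subroutines, so the output is always correct. ∎

## 7. Proofs of the corollaries

*Proof of Corollary 2.* Compute a model in $H_g(k)$. Since $H_g$ is smooth, we can lift it to $W_M$, where $M=gn+2g+2$. Apply Theorem 1 to an affine chart of $H_g$.

If $\mathbf F$ is the matrix of $F$, the $q$-power Frobenius has matrix $\mathbf F\,\sigma(\mathbf F)\cdots\sigma^{n-1}(\mathbf F)$. By repeated doubling, this needs $O(\log(2n))$ multiplications and applications of powers of $\sigma$. Its characteristic polynomial is the Weil polynomial modulo $p^M$. The coefficients of the Weil polynomial have absolute value at most $4^gq^g<p^M/2$, so they are determined. This proves (1).

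Modulo $p$, the operators $F$ and $V$ give the Dieudonné module of $A[p]$, and $V$ restricts to the Cartier operator on regular differentials [Od, §5]. The $a$-number is the corank of this restriction. The Ekedahl–Oort type is read from the canonical filtration, obtained by repeatedly applying the semilinear operations $V$ and $F^{-1}$ to subspaces. This takes boundedly many field operations and applications of $\sigma^{\pm1}$, which proves (2). ∎

*Proof of Corollary 3.* Apply Theorem 1 to the family of nonsingular curves $y^2=x^3+ax+b$, with $6$ inverted and with basis $dx/y,\ x\,dx/y$. This gives the Frobenius matrix of $E$ to precision $M+O(1)$. Corollary 2 gives $\#E(\mathbb F_p)$.

By [H2, §3], this matrix yields the value of the $p$-adic modular form $\mathbf E_2$ at $E$, to the same precision, in time $\tilde O(M\log p)$. By [H2, Thms. 2 and 3], that value and $\#E(\mathbb F_p)$ yield the height modulo $p^M$ in time $\tilde O(M\log^2p+M^2\log p)$. ∎

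*Proof of Corollary 4.* For the binomial coefficient, write $\beta=u/d$ and $\alpha-\beta=v/d$, where $d$ is now a common denominator. Then $u,v\geq1$ and $u+v<d$. We may assume $p>d$.

Consider the Fermat curve $1+x^d+y^d=0$ over $\mathbb Z[1/d!]$. This base ring is principal, so $H^1_{dR}$ is free. For $1\le i,j<d$ with $i+j\ne d$, put
$$\eta_{ij}=x^iy^{j-d}\,\frac{dx}x .$$
This form is regular on the affine curve and has poles of order less than $d$ at infinity. It is regular everywhere if $i+j<d$.

Let $\zeta$ be a primitive $d$-th root of unity. The automorphism $(x,y)\mapsto(\zeta x,\zeta y)$ fixes each point at infinity and multiplies $\eta_{ij}$ by $\zeta^{i+j}\neq1$. So all residues of $\eta_{ij}$ vanish, and its polar parts can be integrated over $\mathbb Z[1/d!]$. Thus $\eta_{ij}$ defines a fixed class in $H^1_{dR}$. Modulo $p$, the operator $V$ sends this class to the class of $\mathcal C(\eta_{ij})$, where $\mathcal C$ is the Cartier operator [Od, §5].

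Put $a=\lfloor up/d\rfloor$, $b=\lfloor vp/d\rfloor$, $i=up-da$ and $j=vp-db$. Then $1\le i,j<d$, and $i+j\equiv(u+v)p\not\equiv0\pmod d$. Using $y^d=-(1+x^d)$, we find
$$\eta_{ij}=(x^uy^{v-d})^p\,(-1)^b\,x^{-da}(1+x^d)^{p-1-b}\,\frac{dx}x .$$
The Cartier operator kills $x^l\,dx/x$ unless $p\mid l$. In the expansion of $x^{-da}(1+x^d)^{p-1-b}$, only the constant term survives. Hence
$$\mathcal C(\eta_{ij})=(-1)^b\binom{p-1-b}{a}\eta_{uv}=(-1)^{a+b}\binom{a+b}a\eta_{uv}.$$

The form $\eta_{uv}$ is regular and nonzero, so its class modulo $p$ is nonzero. Theorem 1 with $n=M=1$ therefore gives $\binom{a+b}a$ modulo $p$. Since $\lfloor\alpha p\rfloor$ is $a+b$ or $a+b+1$, the first assertion follows.

For the factorial, let $d$ be as in the statement and put $a=\lfloor p/d\rfloor$. For $2\le j\le d-1$, the number $\binom{ja}a$ differs from $\binom{\lfloor jp/d\rfloor}a$ by boundedly many explicit unit factors. So we can compute
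$$\prod_{j=2}^{d-1}\binom{ja}a=\frac{((d-1)a)!}{(a!)^{d-1}}\pmod p .$$
Write $p-1-(d-1)a=a+\rho$, with $0\le\rho<d$. Wilson's theorem gives
$$((d-1)a)!\,(a+\rho)!\equiv(-1)^{(d-1)a+1}\pmod p.$$
These two relations determine $(a!)^d$. If $\gcd(d,p-1)=1$, one exponentiation then gives $a!$. ∎

## References

[ABCMT] V. Arul, A. Best, E. Costa, R. Magner, N. Triantafillou, *Computing zeta functions of cyclic covers in large characteristic*, arXiv:1806.02262.

[AGS] S. Abelard, P. Gaudry, P.-J. Spaenlehauer, *Improved complexity bounds for counting points on hyperelliptic curves*, arXiv:1710.03448.

[BBM] P. Berthelot, L. Breen, W. Messing, *Théorie de Dieudonné cristalline II*, Lecture Notes in Math. 930, 1982.

[BGS] A. Bostan, P. Gaudry, É. Schost, *Linear recurrences with polynomial coefficients and application to integer factorization and Cartier–Manin operator*, SIAM J. Comput. 36 (2007).

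[BO] P. Berthelot, A. Ogus, *Notes on Crystalline Cohomology*, Princeton, 1978.

[Bo] J. Booher, *Computing crystalline cohomology and p-divisible groups for curves over finite fields*, arXiv:2601.14006.

[CL] R. Carls, D. Lubicz, *A p-adic quasi-quadratic time point counting algorithm*, IMRN (2009).

[CMTV] X. Caruso, M. Mezzarobba, N. Takayama, T. Vaccon, *Fast evaluation of some p-adic transcendental functions*, arXiv:2106.09315.

[GIT] D. Mumford, J. Fogarty, F. Kirwan, *Geometric Invariant Theory*, 3rd ed., Springer, 1994.

[H1] D. Harvey, *Kedlaya's algorithm in larger characteristic*, IMRN (2007).

[H2] D. Harvey, *Efficient computation of p-adic heights*, arXiv:0708.3404.

[H3] D. Harvey, *Counting points on hyperelliptic curves in average polynomial time*, Ann. of Math. 179 (2014).

[Hu] H. Hubrechts, *Fast arithmetic in unramified p-adic fields*, arXiv:0906.5510.

[Kan] E. Kani, *The number of curves of genus two with elliptic differentials*, J. reine angew. Math. 485 (1997).

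[Kat] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).

[Ke] K. Kedlaya, *Counting points on hyperelliptic curves using Monsky–Washnitzer cohomology*, J. Ramanujan Math. Soc. 16 (2001).

[KR] S. Kunzweiler, D. Robert, *Computing modular polynomials by deformation*, arXiv, 2024.

[La] A. Lauder, *Deformation theory and the computation of zeta functions*, Proc. London Math. Soc. 88 (2004).

[LL] R. Lercier, D. Lubicz, *A quasi quadratic time algorithm for hyperelliptic curve point counting*, Ramanujan J. 12 (2006).

[M1] D. Mumford, *Abelian Varieties*, Oxford, 1970.

[M2] D. Mumford, *Varieties defined by quadratic equations*, in Questions on Algebraic Varieties, C.I.M.E., 1970.

[Od] T. Oda, *The first de Rham cohomology group and Dieudonné modules*, Ann. Sci. ÉNS 2 (1969).

[Oo] F. Oort, *Finite group schemes, local moduli for abelian varieties, and lifting problems*, Compositio Math. 23 (1971).

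[Pi] J. Pila, *Frobenius maps of abelian varieties and finding roots of unity in finite fields*, Math. Comp. 55 (1990).

[R1] D. Robert, *Evaluating isogenies in polylogarithmic time*, IACR ePrint 2022/1068.

[R2] D. Robert, *Some applications of higher dimensional isogenies to elliptic curves*, IACR ePrint 2022/1704.

[RS] M. Rabin, J. Shallit, *Randomized algorithms in number theory*, Comm. Pure Appl. Math. 39 (1986).

[Su] A. Sutherland, *Counting points on superelliptic curves in average polynomial time*, arXiv:2004.10189.

[Tu] J. Tuitman, *Counting points on curves using a map to P¹, II*, Finite Fields Appl. 45 (2017).
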